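\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\LL}{\mathcal L}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Eis}{Eis}

\title[Period relations in all weights and degrees]{Period relations for automorphic induction in all weights and all degrees of coherent cohomology}
\author{Claude}
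\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a cohomological conjugate self-dual cuspidal representation of $GL_n$ over a CM field. If $n$ is even, assume that it descends to unitary groups of every signature. We determine, up to algebraic numbers, the Petersson norms of all algebraic coherent cohomology classes attached to $\Pi$, in every degree and with no condition on the weight. They are products of local periods which are functorial for endoscopy, solvable base change and solvable automorphic induction. If $\Pi$ is induced from a Hecke character, they are the CM periods of that character for all CM types. This extends a theorem of J. Lin on holomorphic forms.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Motives with the same $L$-function should have the same periods. For unitary Shimura varieties this predicts relations between Petersson norms on different groups. J. Lin proved one such relation in \cite{Lin1}. Let $L$ be a CM field, cyclic of degree $n$ (odd, say) over an imaginary quadratic field, and let $\Pi$ be induced from a regular conjugate self-dual Hecke character $\chi$ of $L$. Harris's period $P^{(s)}(\Pi)$ is the norm of an arithmetic holomorphic form in signature $(n-s,s)$ \cite{Ha97}. Under a supercuspidality hypothesis, Lin showed that it is an algebraic multiple of a CM period $p(\check\chi,\Phi_{s,\chi})$. Only $n+1$ of the $2^n$ CM types of $L$ appear in this way. We shall see that the others come from non-holomorphic forms.

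\medskip

Let $F$ be any CM field and $V$ a hermitian space of dimension $n$ over $F$. Let $\pi$ be a cuspidal representation of $U(V)$ whose base change $\Pi$ is a cohomological isobaric sum of unitary cuspidal representations. At an archimedean place $v$, the discrete series $\pi_v$ is described by its infinitesimal character $a_{v,1}>\dots>a_{v,n}$ and by signs $\e_{v,1},\dots,\e_{v,n}$. Let $P(\pi)$ be the normalized Petersson norm of an algebraic coherent cohomology class in $\pi$. We attach to $\Pi$ local periods $x_{v,i}(\Pi)$. Our main result, Theorem \ref{main}, is that
$$P(\pi)\sim\prod_{v,i}x_{v,i}(\Pi)^{\e_{v,i}}$$
up to a non-zero algebraic number. If $\Pi$ is cuspidal and $n$ is odd, this holds for \emph{all signs and all weights}, with no hypothesis. For $n$ even we need the usual assumption that $\Pi$ descends to every signature. No assumption on $\Pi$ is needed if $\pi$ is holomorphic, or if all the gaps $a_{v,i}-a_{v,i+1}$ exceed $1$.

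The local periods are functorial for endoscopy, solvable base change and solvable automorphic induction. These are the three cases proposed in \cite{Lin1}. In particular, if $\Pi$ is induced from $\chi$, then
$$P(\pi)\sim p(\check\chi,\Phi_\pi),$$
where the CM type $\Phi_\pi$ is read off from the signs (Theorem \ref{AI}).

\medskip

The closest earlier results are the following. For holomorphic forms, Lin treated cyclic induction and base change in \cite{Lin2}. In \cite{Lin3} she proved the factorization over archimedean places, for $5$-regular weights or under a non-vanishing hypothesis. In higher degree, Grobner, Harris and Lin \cite{GHL} treated ball quotients of $(n+4)$-regular weight, assuming the rationality of an archimedean integral. Januszewski \cite{Ja} has since computed that integral.

The conditions on the weight have two sources. First, a gap equal to $1$ is seen only by central $L$-values, whose character twists are not known to be non-zero in general. Second, restriction to a smaller unitary group may close such a gap. It then leads to limits of discrete series, which cannot be globalized at will. Both difficulties occur for constant coefficients.

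\medskip

The proof goes as follows. We define $x_{v,i}(\Pi)$ by twisting with representations of large rank instead of characters, since non-vanishing can then be proved. We compare representations of the same infinity type, as Chen does in \cite{Ch}, and we pad with characters, as in the method of Mahnkopf used in \cite{Lin2}. Next we combine restriction of coherent classes with the Ichino--Ikeda formula. This strategy is that of \cite{Ha14,GHL}, and it succeeds as long as no gap closes. The remaining case is treated in Section \ref{general}. We build the required limit of discrete series endoscopically on $U(3n+3)$, and pair it with an Eisenstein class on $U(3n+2)$ whose boundary value comes from $\pi$.

Our relations hold modulo $\Qb^\times$. Unlike \cite{Lin1,Lin3}, we do not determine the number field.

\section{CM periods}

\subsection{Notation}

Fix $\Qb\subset\C$. We write $x\sim y$ if $x$ and $y$ are non-zero and have the same class in $\mathbb P=\C^\times/\Qb^\times$. This group is uniquely divisible. Put $\varpi=2\pi i$.

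Let $F$ be a CM field whose maximal real subfield $F^+$ has degree $d$. Fix an embedding $\iota_v$ at each archimedean place $v$. In a CM extension of $F$ we use the embeddings above these. We write $[G]$ for the adelic quotient of a group $G$. All $L$-functions are taken without archimedean factors.

A \textbf{type} of rank $n$ is a family $(a_{v,1}>\dots>a_{v,n})_v$ whose entries all lie in $\Z$ or all lie in $\frac12+\Z$. This alternative is its \textbf{parity}. A \textbf{regular representation} of this type is an isobaric sum of tempered cuspidal representations over $F$ whose parameter at $v$ is $\bigoplus_i(z/\bar z)^{a_{v,i}}$. Its finite part is defined over $\Qb$ \cite{Cl}. Every type is that of a sum of conjugate self-dual characters.

\subsection{Periods of Hecke characters}

For a character $\chi$ of integral type $(a_v)$, put $x_v(\chi)=p(\check\chi,\bar\iota_v)\in\mathbb P$, where $p$ is the CM period of \cite[\S1.2]{Lin1} and $\check\chi=\chi^{-1,c}$. For half-integral types we take the square root of the period of $\chi^2$. By \cite[Proposition 1.1]{Lin1}, $x_v$ is multiplicative and depends only on the type. Moreover $p(\check\chi,\iota_v)=x_v(\chi)^{-1}$, and $x_w(\chi\circ N_{L/F})=x_v(\chi)$ for $w\mid v$. Blasius's theorem \cite[Theorem 1.1]{Lin1} says that every non-zero critical value satisfies
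\begin{equation}\label{blasius}
L(m,\chi)\sim\varpi^{dm}\prod_vx_v(\chi)^{\sgn a_v}.
\end{equation}

\begin{lem}\label{katz}
Given finitely many characters $\chi_i$ of half-integral type, there is a character $\nu$ of finite order with $L(\frac12,\chi_i\nu)\neq0$ for all $i$.
\end{lem}

\begin{proof}
Take an odd prime $p$ totally split in $F$, so that all CM types are ordinary. Let $\Gamma$ be the Galois group of the compositum of the $\Z_p$-extensions of $F$. On twists of $\chi_i$ by characters of $\Gamma$, the $p$-adic $L$-function of \cite{Ka,HT} is a power series with bounded coefficients. It is non-zero, because it also interpolates values in the range of absolute convergence. The product of these series cannot vanish at all characters of finite order.
\end{proof}

\section{Base change and branching}

\subsection{Base change for unitary groups}

A \textbf{parameter} of rank $n$ is an isobaric sum $\Pi$, on $GL_n$, of distinct conjugate self-dual regular cuspidal representations with entries in $\frac{n-1}2+\Z$. Temperedness of the summands is automatic \cite{Ca}. Different summands may share entries, so $\Pi$ itself need not be regular. We write $\omega_\Pi$ for its central character, and put $\Ad(\Pi)=L(1,\Pi,\mathrm{As}^{(-1)^n})$.

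We use the endoscopic classification \cite{Mok,KMSW}, as completed in \cite{AG,HD}. Every cuspidal representation of $U(V)$ has a weak base change. If this is generic, it is compatible with local base change everywhere. The members of a local Vogan packet are labelled by characters of a component group. A family of members for $\Pi$ defines a cuspidal representation of some $U(V)$ exactly when the product of its labels is trivial on the global component group. It then has multiplicity one.

Let $\pi$ have parameter $\Pi$, and let $v$ be archimedean. There is an orthogonal basis $e_1,\dots,e_n$ of $V_v$, defined over $\Qb$, in which $\pi_v$ is the (limit of) discrete series with Harish-Chandra parameter $\lambda=(a_1\geq\dots\geq a_n)$ and positive roots $e_i-e_j$, $i<j$. Let $\e_i$ be the sign of the vector $e_i$. We call $\e_1\cdots\e_n$ the \textbf{word} of $\pi_v$. The holomorphic words are $+^p-^q$. The complex conjugate $\bar\pi$ has the opposite entries and the reversed words.

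\begin{hyp}\label{D}
The parameter $\Pi$ is regular. Every family of words, after changing all signs at some places if necessary, is that of a cuspidal representation with parameter $\Pi$.
\end{hyp}

\begin{lem}\label{descent}
Let $\Pi$ be a regular parameter.
\begin{enumerate}
\item If $\Pi$ is cuspidal, Hypothesis \ref{D} holds in each of the following cases: $n$ is odd; $\Pi$ descends to every signature; $\Pi$ descends to a group which is not quasi-split at some finite place.
\item Let $F'/F$ be a CM extension of even degree over which the summands of $\Pi$ have cuspidal base changes. Any word, taken at all places, occurs for $\Pi_{F'}$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) the product formula is a single sign condition, whose archimedean factors depend only on the signatures. This settles the second case. In the first case we correct the sign by changing all signs at one place. In the third we choose between the two hermitian spaces at the given finite place. In (2), take trivial labels at the finite places, for a Whittaker datum defined over $F^+$. The archimedean labels then cancel in pairs.
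\end{proof}

\subsection{Gan--Gross--Prasad periods}

Let $V=W\oplus\mathbb H^r\oplus\ell$ have dimension $N$, where $\mathbb H$ is a hyperbolic plane and $\ell$ is a line. Let $\sigma$ and $\pi$ be tempered representations of $U(V)$ and $U(W)$, with base changes $\Sigma$ and $\Pi$. A local pair $(\sigma_v,\pi_v)$ is \textbf{distinguished} if $\sigma_v\otimes\bar\pi_v$ has a non-zero Bessel functional. For $r=0$ this means $\Hom_{U(W_v)}(\sigma_v,\pi_v)\neq0$. We use the following local results \cite{GGP,BP1,BP2,He,Xue,SV}.

\begin{itemize}
\item[(L1)] Given $\ell_v$, exactly one pair in the Vogan packets is distinguished, and its functional is unique up to a scalar. The label of $\pi_v$ is given by the root numbers of the summands of $\Pi_v^\vee$ tensored with $\Sigma_v$, in a normalization independent of $r$.
\item[(L2)] A pair is distinguished if and only if the integral of its matrix coefficients over the Bessel subgroup is not identically zero. In that case $\sigma_v$ is also distinguished with a summand of $\Ind(\tau\otimes\pi_v)$, for every tempered $\tau$ on $GL_r$. For $r=0$, the Plancherel formula then shows that $\pi_v$ is weakly contained in the restriction of $\sigma_v$, and $\sigma_v$ in $\Ind_{U(W_v)}^{U(V_v)}\pi_v$.
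\item[(L3)] For (limits of) discrete series at a real place, merge the two lists of entries in decreasing order. The pair is distinguished if and only if neighbours from the same list have opposite signs and neighbours from different lists have equal signs.
\end{itemize}

We also use the following global results \cite{BPCZ}, \cite[\S\S1.2--1.3]{BPC}.

\begin{itemize}
\item[(G1)] Let $\Sigma,\Pi$ be parameters. Some cuspidal pair with these parameters has a non-zero Bessel period $\mathcal B$ if and only if $L(\frac12,\Sigma\times\Pi^\vee)\neq0$. For factorizable vectors, up to a factor in $\Qb^\times$,
\begin{equation}\label{II}
\frac{|\mathcal B(\varphi,\bar\phi)|^2}{\|\varphi\|^2\|\phi\|^2}=\varpi^{dN(N+1)/2}\,\frac{L(\frac12,\Sigma\times\Pi^\vee)}{\Ad(\Sigma)\Ad(\Pi)}\prod_{v\in S}I_v.
\end{equation}
Here $S$ is a large finite set, and $I_v$ is the integral in (L2) divided by the squared norms of the local vectors.
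\item[(G2)] Let $\tau$ be a sum of unitary cuspidal representations which, together with their conjugate duals, are pairwise distinct. Suppose that $\Sigma$ is cuspidal and that $\sigma$ is not orthogonal, on $[U(W\oplus\mathbb H^r)]$, to the Eisenstein series induced from $\tau\otimes\pi$. Then $L(\frac12,\Sigma\times\tau^\vee)\ne0$.
\end{itemize}

Global measures are Tamagawa measures, and compact open subgroups have rational volumes. By Hirzebruch proportionality, formal degrees at infinity are then rational. At finite places $I_v$ is algebraic on algebraic vectors. Indeed, by Casselman's asymptotics and the rationality of $p$-adic integrals, it is a value of a rational function with algebraic coefficients at an algebraic point.

\subsection{Existence of non-zero periods}

The first lemma uses the method of Burger and Sarnak \cite{BS}, applied to coherent cohomology in \cite{Ha14}.

\begin{lem}\label{BS}
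Let $G=U(W\oplus\ell)$ and $H=U(W)$, and let $(\sigma_\infty,\pi_\infty)$ be distinguished. Suppose that one member comes from a given cuspidal representation with a parameter, and that the other is a discrete series. Then the other comes from a cuspidal representation with cuspidal parameter, such that the global period is non-zero.
\end{lem}

\begin{proof}
Let $S$ consist of the archimedean places and a split place $u$. Complete the discrete series by a unitary supercuspidal representation at $u$, and call the result $\rho_S$.

Suppose that $\sigma$ is given. Let $\mathcal H\subset L^2([H])$ be the closed span of the restrictions of its forms. For $x\in H_S$, average the function $g\mapsto\varphi(gx)\overline{\varphi(g)}$ by Hecke operators of $SL_N$ at another split place. By strong approximation and the Howe--Moore theorem, these averages tend pointwise and boundedly to its projection on the functions of $\det g$. Now $\det$ maps $[H]$ onto $[U(1)]$. Integration over $[H]$ therefore exhibits $\langle\sigma(x)\varphi,\varphi\rangle$ as a limit of convex combinations of coefficients of $\mathcal H$. So $\mathcal H$ weakly contains $\sigma_S|_{H_S}$.

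Suppose that $\pi$ is given, and take $\phi\in\pi$. Let $\mathcal H\subset L^2([G])$ be the closed span of the convolutions of the measure $\phi\,dh$ with test functions. Choose decreasing compact open subgroups $K_m\subset G(\A^S)$ which shrink at one place to a subgroup of $H$, and whose intersection with $H$ is constant and fixes $\phi$. For the test function $f_S\otimes1_{K_m}$, the squared norm of the convolution is a sum over $\gamma\in G(F^+)$. After normalization, the terms with $\gamma\notin H$ disappear as $m\to\infty$, by dominated convergence. The other terms give the squared norm of the vector defined by $f_S$ and $\phi$ in $\Ind_{H_S}^{G_S}\pi_S$. So $\mathcal H$ weakly contains this representation.

In both cases $\mathcal H$ weakly contains $\rho_S$, by (L2). The part of $\mathcal H$ which is supercuspidal at $u$ is cuspidal. Hence there are cuspidal representations with non-zero period and cuspidal base change whose archimedean components tend to $\rho_\infty$.

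Write such a base change at $v$ as $\bigoplus z^{p_i}\bar z^{-q_i}$, with $p_i+q_i\in\Z$. Both $\{p_i\}$ and $\{q_i\}$ represent the infinitesimal character. Also $|\mathrm{Re}(p_i-q_i)|$ is bounded by a constant less than $1$ \cite{MS}. The limiting entries are real and at least $1$ apart. So eventually $p_i=q_i\in\frac12\Z$, and the infinitesimal character is that of $\rho_v$. The component then lies in the finite packet of $\rho_v$, and eventually equals $\rho_v$.
\end{proof}

\begin{lem}\label{NV}
Let $B_1,\dots,B_k$ be regular representations whose distinct cuspidal summands have total rank $r$. Let $T$ be a type of rank $M\geq2r+2$ whose last $2r$ gaps at each place are at least $M$. There is a regular cuspidal $A$ of type $T$ with $L(\frac12,A\times B_j^\vee)\neq0$ for all $j$.
\end{lem}

\begin{proof}
Let $\tau$ be the sum of the distinct summands. After twisting by a character, we may assume that $T$ has entries in $\frac{M-1}2+\Z$ and that $\tau$ is as in (G2). Let $\sigma_\infty$ have type $T$ and words $+^{M-2r}(-+)^r$. Its parameter is at least $M$ on each positive non-compact root, so it is integrable \cite{HS}.

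Take $W$ and $\ell$ positive definite, with $\dim W=M-2r-1$. Put $H=U(W\oplus\mathbb H^r)$ and $G=U(W\oplus\mathbb H^r\oplus\ell)$. Poincar\'e series on the compact quotient $[U(W)]$ give a representation $\pi$, supercuspidal at a split place $u$, whose entries interlace the first $M-2r$ entries of $T$. Let $S$ consist of $u$ and the archimedean places.

Let $f_S$ be the product of a coefficient of $\sigma_\infty$ and a supercuspidal coefficient at $u$, cut off to a large compact range of $|\det|_u$. By (L2), (L3) and weak approximation, we can choose $f_S$ and a unitary Eisenstein series $E$ induced from $\tau\otimes\pi$ so that $\int_{H_S}f_S\bar E\neq0$. Take $K_m$ as in the previous proof, and let $\varphi_m$ be the Poincar\'e series of $f_m=f_S\otimes1_{K_m}$. It is a cusp form, and
$$\int_{[H]}\varphi_m\bar E=\sum_{\gamma\in G(F^+)/H(F^+)}\int_{H(\A)}f_m(\gamma h)\overline{E(h)}\,dh.$$
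The Poincar\'e series of $|f_1|$ is bounded, and $E$ is integrable on $[H]$. By dominated convergence the sum tends to its non-zero term $\gamma=1$. Some constituent of $\varphi_m$ is thus not orthogonal to $E$. Its base change is cuspidal of type $T$, and (G2) applies.
\end{proof}

\section{Automorphic periods}

\subsection{Periods of coherent cohomology classes}\label{coh}

We give $U(V)$ the Shimura datum in which $h(z)$ acts by $1$ on the positive basis vectors and by $\bar z/z$ on the negative ones. Let $K$ be its centralizer, and let $E_{ij}$ be the elementary matrices. Then $\mathfrak p^-$ is spanned by the $E_{ij}$ with $(\e_i,\e_j)=(-,+)$.

Let $\pi$ have parameter $\Pi$. We allow repeated entries only in pairs with signs $(+,-)$. The minimal $K$-type of $\pi_\infty$ has highest weight $\Lambda=\lambda+\rho_n-\rho_c$, where $\rho_n,\rho_c$ are the half sums of the non-compact and compact positive roots. Let $\mathbf e\in\wedge^q\mathfrak p^-$ be the product of all $E_{ij}\in\mathfrak p^-$ with $i<j$. Let $R$ be the irreducible $K$-module over $\Qb$ such that $\mathbf e\otimes\mathbf r$ has weight $\Lambda$, where $\mathbf r$ is a highest weight vector of $R^\vee$.

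The $\bar\partial$-cohomology of $\pi_\infty\otimes R$ is a line in degree $q$. No other member of the packet contributes in that degree \cite{BHR}: those which contribute to $R$ arise by reversing repeated pairs, which raises the degree.

The module $R$ defines an automorphic vector bundle, with canonical and subcanonical extensions over $\Qb$ \cite{Ha90}. The cohomology of the canonical extension is computed by automorphic forms \cite{Su}. All forms with the Hecke eigenvalues of $\Pi$ are cuspidal, since $\Pi$ does not come from a proper Levi subgroup. By Serre duality, the $\Pi$-parts of the cohomology of the two extensions therefore coincide, and consist of harmonic cusp forms. The $\pi_f$-part in degree $q$ is one copy of $\pi_f$, defined over $\Qb$.

\begin{df}
A form $\varphi\in\pi$ is \textbf{algebraic} if $\varphi=\omega(\mathbf e\otimes\mathbf r)$ for a harmonic form $\omega$ whose class is defined over $\Qb$. For such a $\varphi\neq0$ we put, in $\mathbb P$,
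$$Q(\pi)=\|\varphi\|^2,\qquad P(\pi)=Q(\pi)\prod_vx_v(\omega_\Pi).$$
\end{df}

These classes do not depend on $\varphi$, by uniqueness of the invariant hermitian form on $\pi_f$. The second factor in $P(\pi)$ accounts for the passage to the similitude group. With it, $P(\pi)$ has the normalization of $P^{(s)}$ in \cite{Ha97,Lin1} when $\pi$ is holomorphic. For $n=1$, the definition of CM periods and \cite[Proposition 1.2]{Lin1} give
\begin{equation}\label{rankone}
Q(\pi)=\prod_{\e_v=-}x_v(\Pi)^{-2},\qquad P(\pi)=\prod_vx_v(\Pi)^{\e_v}.
\end{equation}

Let $D$ be the dimension of the Shimura variety. The trace map of Serre duality is $\varpi^{-D}$ times integration. An invariant volume form with algebraic coefficients has total volume in $\varpi^D\Qb^\times$, by proportionality. So the Serre pairing is an algebraic multiple of the Tamagawa integral. For discrete series it follows that
\begin{equation}\label{serre}
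P(\bar\pi)=P(\pi)^{-1}.
\end{equation}

\subsection{Special values for $GL_{N+1}\times GL_N$}

Put $\LL(A,B)=L(\frac12,A\times B^\vee)$. Let $\bA$ be the sum of a regular representation and of characters $\xi|\cdot|^s$, with $\xi$ unitary and $s\geq2$. Let $\bB$ be such that $\bB^\vee$ has the same form. To a summand $z^p\bar z^{-q}$ of an archimedean parameter we attach the closed interval with ends $p$ and $q$; it is a point for a unitary summand.

We call $(\bA,\bB)$ \textbf{balanced} if the ranks differ by one, the ends lie in $\frac{k-1}2+\Z$ for the member of rank $k$, and at each place all the intervals are disjoint and belong alternately to $\bA$ and $\bB$. The following statement is classical when the larger member is cuspidal. We need it when both are Eisenstein.

\begin{prop}\label{betti}
There are non-zero numbers $p(\bA)$, $p(\bB^\vee)$ and $c(\bA_\infty,\bB_\infty)$, depending only on the indicated data, such that every balanced pair satisfies
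$$\LL(\bA,\bB)\in\Qb\cdot p(\bA)\,p(\bB^\vee)\,c(\bA_\infty,\bB_\infty).$$
\end{prop}

\begin{proof}
By symmetry, let $\bA$ live on $G=GL_{N+1}$, and put $H=GL_N$.

\emph{Rational structures.} Realize $\bA$ as a standard module. No two of its cuspidal data differ by a power of the norm, so its Eisenstein series is holomorphic \cite{MW}. This embeds $\bA$ in the automorphic forms. The Whittaker coefficient is injective on it, by Shahidi's formula and \cite{JS}. As the intervals are disjoint, $\bA_\infty$ is irreducible, generic and cohomological. Its cohomology begins with a line in degree $b=dN(N+1)/2$ \cite[\S1.1]{JLS}.

Let $X$ be the locally symmetric space of $G$, with the corresponding coefficients. Let $\m$ be the Hecke ideal of $\bA$ away from a large finite set. By \cite{Fr,FS}, the automorphic forms localized at $\m$ are the derivatives of our Eisenstein series. They form the module induced from the cuspidal data tensored with polynomials on the split centre of the Levi subgroup. Thus $H^b(X)_\m\cong\bA_f$, by \cite[III.3.3]{BW}. This module has only scalar endomorphisms. Its Betti $\Qb$-structure and that given by $\Qb$-valued Whittaker functions therefore differ by a scalar $p(\bA)$. Define $p(\bB^\vee)$ likewise.

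The $\m$-part of the cohomology of every Borel--Serre stratum vanishes below degree $b$. Indeed, by Kostant's theorem and \cite{Fr} for the Levi subgroup, it is computed by representations which induce to $\bA_\infty$. By \cite[III.3.3]{BW}, a class of lower degree would give cohomology of $\bA_\infty$ in that degree.

\emph{Test vectors.} Let $P_1$ and $P_2$ be the stabilizers of the last coordinate form and of the last basis vector $e_{N+1}$. Choose two unramified places $u_1,u_2$. Take the component of $\varphi\in\bA$ at $u_i$ in the bottom piece of the Bernstein--Zelevinsky filtration for $P_i$. This piece has no coinvariants under the unipotent radical of a proper parabolic subgroup of $G$, if that radical lies in $P_i$.

The local Rankin--Selberg integral at $\frac12$ is non-zero on this piece. At $u_1$ the piece gives all compactly supported Kirillov functions. At $u_2$ we use the local functional equation, whose gamma factor is finite and non-zero because all exponents are $0$ or at least $2$.

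Now let $Y\subset F^{N+1}$ be a proper non-zero subspace and $g\in G(\A_f)$. Call $(Y,g)$ \emph{good} if, modulo the level subgroup, $g_{u_1}^{-1}Y$ lies in the span of $e_1,\dots,e_N$, or $g_{u_2}^{-1}Y$ contains $e_{N+1}$. The constant term of $\varphi$ along the stabilizer of $Y$ then vanishes on $G_\infty g$.

\emph{Relative cohomology.} Let $Z$ be the union of the open boundary faces all of whose subspaces are good. It is open in the boundary, and stable under Hecke operators away from $u_1,u_2$. The Gysin sequences of its stratification give $H^{b-1}(Z)_\m=0$. So
$$H^b(X\cup Z,Z)_\m\longrightarrow H^b(X)_\m$$
is injective. The differential form attached to $\varphi$ is rapidly decreasing near every point of $Z$. Such forms give a fine resolution of the extension by zero \cite{Bo}, so it defines a relative Hecke eigenclass. By injectivity, this class is algebraic when its image is.

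The closure of the image of $X_H=H(F)\backslash H(\A)/K_H$, with $K_H$ compact, lies in $X\cup Z$. To see this, cut a Siegel set of $H$ according to the position of $1$ among the diagonal entries. Each piece lies in a Siegel set of $G$ for the flag of an ordered basis $e_1,\dots,e_k,e_{N+1},e_{k+1},\dots,e_N$. Every subspace of this flag is good at every point of $H(\A_f)$. Hence the relative class restricts to a class in $H^b_c(X_H)$, compatibly with $\Qb$-structures.

\emph{The integral.} Pair this class with the class of a form in $\bB^\vee$. The degrees add up to $\dim X_H=dN^2$. The pairing is the global Rankin--Selberg integral, which is entire in $s$ because $\varphi|_H$ is rapidly decreasing. Since $\varphi$ is cuspidal on $P_1(\A)$, it has the usual Whittaker expansion there. So the integral unfolds, and equals $\LL(\bA,\bB)$ times local factors. The finite ones are algebraic and can be made non-zero. The archimedean one depends only on $\bA_\infty,\bB_\infty$. It is non-zero for all balanced generic cohomological pairs, by \cite[Theorem 1.6]{JLS}.
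\end{proof}

\subsection{Special values for $GL_n\times GL_{n'}$}

\begin{prop}\label{local}
One can attach to each entry $a_{v,i}$ of each regular representation $A$ a class $x_{v,i}(A)\in\mathbb P$, equal to $x_v(A)$ for characters, with the following properties.
\begin{enumerate}
\item The class of an entry is unchanged under regular isobaric sums, and under base change to a solvable Galois CM extension. It is inverted by passing to $A^\vee$.
\item Let $A,B$ have ranks $n,n'$ and entries $a_{v,i},b_{v,j}$. Let $m$ be critical for $A\times B^\vee$. Suppose that $m=\frac12$, or that $n'=1$ and $m\geq\frac52$. If the value is non-zero, then
\begin{equation}\label{RS}
L(m,A\times B^\vee)\sim\varpi^{dnn'm}\prod_{v,i,j}\bigl(x_{v,i}(A)/x_{v,j}(B)\bigr)^{\sgn(a_{v,i}-b_{v,j})}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Fix $A,A'$ of the same type. Let $B$ have the opposite parity; we allow it to contain a character $\xi|\cdot|^{-s}$ with $s\ge2$. Put $\phi(B)=\LL(A,B)/\LL(A',B)\in\mathbb P$ when both values are non-zero.

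\emph{Step 1.} Suppose that $\phi(B)$ and $\phi(B')$ are defined. Suppose that, at each place, their intervals are contained in disjoint intervals $J_k$ which avoid the entries of $A$, each $J_k$ being the convex hull of one interval of $B$ and one of $B'$. We claim that $\phi(B)=\phi(B')$.

By Lemma \ref{NV}, choose $C$ with $\LL(C,B)\LL(C,B')\neq0$ such that $A\boxplus C$ is regular and its entries avoid, separate and surround the $J_k$. Next choose $D$ with non-zero values against $A$, $A'$ and $C$. We give it one entry in each gap of $A\boxplus C$ containing no $J_k$, and widely spaced further entries below all the others. Its rank can be any large integer. Finally let $\Xi$ be a sum of characters $\xi|\cdot|^2$ with one interval just below each further entry. For the right parity of the rank, both $\bA=\Xi\boxplus A\boxplus C$ and $\bA'=\Xi\boxplus A'\boxplus C$ are balanced with $B\boxplus D$ and with $B'\boxplus D$. Values involving non-unitary characters are non-zero by absolute convergence. Proposition \ref{betti} gives
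$$\phi(B)\phi(D)=p(\bA)/p(\bA')=\phi(B')\phi(D).$$

\emph{Step 2.} In particular, for regular $B$, $\phi(B)$ depends only on the type. For any type $T$, Lemma \ref{NV} gives arbitrarily remote types $U$ such that $\phi(U)$ and $\phi(T\cup U)$ are defined. Put $\phi(T)=\phi(T\cup U)/\phi(U)$. Comparison with a third remote type shows that this is independent of $U$ and multiplicative in disjoint unions.

The union of two disjoint types of rank one is unchanged when their entries at one place are exchanged. So the effect on $\phi$ of changing one entry does not depend on the other entries. By Step 1, there is no effect unless an entry of $A$ is crossed. Let $z_{v,i}(A,A')^2$ be the effect of replacing $a_{v,i}+\frac12$ by $a_{v,i}-\frac12$.

Now take $B$ empty in Step 1. Compare $D$ with a representation whose type has one more entry $b_v^+$ at the top and one more entry $b_v^-$ at the bottom. Both are balanced with $\bA$ and $\bA'$, so $\phi(b^+)\phi(b^-)=1$. Therefore
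\begin{equation}\label{ratio}
\phi(B)=\prod_{v,i,j}z_{v,i}(A,A')^{\sgn(a_{v,i}-b_{v,j})}.
\end{equation}
By Step 1, this also holds for $B=\xi|\cdot|^{-s}$ when $s+\frac12$ is critical.

\emph{Step 3.} We can compute $z_{v,i}$ from any two test representations whose types differ only by $a_{v,i}\pm\frac12$. Lemma \ref{NV} provides such a pair for any finite set of representations at once. Hence $z(A,A')z(A',A'')=z(A,A'')$, and $z$ is compatible with isobaric sums.

If $A^0$ is a sum of characters, let $x(A^0)$ be the family of their CM periods. For two such sums of the same type, Lemma \ref{katz} and \eqref{blasius} give $z(A^0,A^1)=x(A^0)/x(A^1)$. So
$$x(A)=z(A,A^0)\,x(A^0)$$
is independent of $A^0$ and compatible with isobaric sums.

The functional equation gives $\LL(A,B)\sim\LL(B,A)=\LL(A^\vee,B^\vee)$, and hence the assertion on duals. Let $L/F$ be cyclic. Choose test representations $B$ over $L$ with different entries at different places. Their inductions \cite{AC} are test representations over $F$, and $\LL(A_L,B)=\LL(A,AI(B))$. Thus $z$, and so $x$, is compatible with cyclic base change. This proves (1).

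\emph{Step 4.} For $m\geq\frac52$, formula \eqref{RS} follows from \eqref{ratio} and \eqref{blasius}. For $m=\frac12$, let $e(A,B)$ be the quotient of its two sides. It is multiplicative in isobaric sums. By \eqref{ratio} and symmetry, it is unchanged when one argument is replaced by another of the same type, as long as it is defined.

By Lemma \ref{katz}, take sums of characters $A^0,B^0$ of the types of $A,B$ with $\LL(A^0,B^0)\neq0$. By Lemma \ref{NV}, take $C$, and $C'$ of the type of $A\boxplus C$, both with non-zero values against $B$ and $B^0$. Then
$$e(A,B)=\frac{e(C',B)}{e(C,B)}=\frac{e(C',B^0)}{e(C,B^0)}=e(A^0,B^0)=1.\qedhere$$
\end{proof}

For a parameter which is not regular, we define $x_{v,i}$ through its summands, listing equal entries in any fixed order.

\section{Period relations}

\subsection{Archimedean calculations}

In this subsection $G\supset H$ are real unitary groups of ranks $n$ and $n-1$. Translation functors were applied to such branching problems in \cite{HKS,KS}.

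\begin{df}
Let $\sigma$ have entries $a_i$ and signs $\e_i$, and suppose that the numbers $b_i=a_i+\e_i/2$ are strictly decreasing. Let $\pi$ be the discrete series obtained from the list $(b_i,\e_i)$ by deleting either the first term, if its sign is $+$, or the last, if its sign is $-$. We call $(\sigma,\pi)$ a \textbf{link}.
\end{df}

Links are distinguished by (L3), so there is an isometric $H$-embedding $J:\pi\to\sigma$. Dualizing and changing the sign of the form exchanges the two kinds of link, so we consider the first. Let $u$ be a unit highest weight vector in the minimal $K$-type $\Theta$ of $\sigma$. Under $K\cap H$ it generates the subspace $\Theta'$ on which $E_{11}=\Lambda_1$. This is a copy of the minimal type of $\pi$. Put $c=\|J^*u\|^2$. On highest weight vectors, $I_v$ is $c$ divided by the formal degree of $\pi$.

\begin{prop}\label{constant}
Let $m_j$ be the number of minus signs before position $j$. Then
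$$c=\prod_{j>1,\ \e_j=+}\frac{a_1-a_j+m_j}{a_1-a_j}\prod_{i<j,\ (\e_i,\e_j)=(-,+)}\frac{a_i-a_j-1}{a_i-a_j}\ \in\mathbb Q_{>0}.$$
\end{prop}

For discrete series of $U(n-1,1)$ this is, after dualizing, \cite[Theorem A]{Ja}.

\begin{proof}
\emph{Translation.} Fix $j>1$ such that $a_j$ is not repeated. Put $\mu=-\e_je_j$, and suppose that $\lambda+\mu$ defines a link $(\sigma_+,\pi_+)$, with embedding $J_+$ and constant $c_+$. Let $\mathsf S$ be the standard representation if $\e_j=-$, and its dual otherwise. Under $H$ we have $\mathsf S=\mathsf S'\oplus\C$. Put $\Omega=\sum E_{ab}\otimes E_{ba}$, and let $\Omega'$ be the sum over $a,b>1$. The translates $\sigma_+\subset\sigma\otimes\mathsf S$ and $\pi_+\subset\pi\otimes\mathsf S'$ are the generalized eigenspaces of $\Omega$ and $\Omega'$ for the same eigenvalue $-\e_ja_j-\frac{n-1}2$. We normalize their metrics by the invariant hermitian forms of the tensor products, up to sign.

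On $\pi_+$, the operator $(\Omega-\Omega')(J\otimes1)$ is an $H$-map to the distribution vectors of $\sigma\otimes\C$. It vanishes, since $(\sigma,\pi_+)$ violates (L3). So $J\otimes1$ maps $\pi_+$ to the distribution vectors of $\sigma_+$, and equals $tJ_+$ by (L1). Applying an approximate identity of $G$ and comparing hermitian forms gives $|t|=1$.

Let $y$ be a unit highest weight vector of weight $\Lambda+\mu$ in $\Theta\otimes\mathsf S$. Its $E_{11}$-weight shows that it lies in $\Theta'\otimes\mathsf S'$. Let $w$ be the squared norm of its projection to $\sigma_+$, and define $w'$ likewise in $\pi\otimes\mathsf S'$. Pair $y$ with the image under $J\otimes1$ of the highest weight vector of $\pi_+$. Computing in $\sigma_+$ and in $\pi\otimes\mathsf S'$, we get
\begin{equation}\label{rec}
c_+w=cw'.
\end{equation}

\emph{The numbers $w$.} For a set $\Delta$ of positive roots put
$$\theta(\nu,\Delta)=\prod_{\alpha\in\Delta,\ \langle\alpha,\mu\rangle=1}\Bigl(1+\frac1{\langle\nu,\alpha\rangle}\Bigr).$$
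We claim that $w=\theta(\lambda,\Delta^+)/\theta(\lambda+\rho_n,\Delta_c^+)$, where $\Delta_c^+$ is the set of compact positive roots.

Let $M$ be the Verma module with lowest vector $v_0$ of weight $\lambda+\rho$. The derived Zuckerman functor sends $M$ and its $\mathfrak k$-summand $M_0=U(\mathfrak k)v_0$ to $\sigma$ and $\Theta$. It commutes with tensoring by $\mathsf S$, with the centre and with restriction to $\mathfrak k$ \cite{KV}. So we may compute in $M\otimes\mathsf S$.

Let $\mathsf S$ be standard; the dual case is symmetric. Let $r_k^{(t)}$ be the coefficient of $v_0\otimes e_k$ in $\Omega^t(v_0\otimes e_k)$. The commutation relations give
$$r_k^{(t+1)}=l_kr_k^{(t)}+\sum_{i>k}r_i^{(t)},\qquad l_k=a_k-\tfrac{n-1}2.$$
The corresponding coefficient of $(z-\Omega)^{-1}$ for $k=j$ is therefore $\frac1{z-l_j}\prod_{i>j}(1+\frac1{z-l_i})$. Taking the residue, $v_0\otimes e_j$ projects to $\theta(\lambda,\Delta^+)$ times the $\mathfrak g$-lowest vector with leading term $v_0\otimes e_j$. For $\mathfrak k$ and $M_0$ the factor is $\theta(\lambda+\rho_n,\Delta_c^+)$. The first projection factors through the second, by weights, and $M\to M_0$ sends the one lowest vector to the other. This proves the claim.

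The same formula holds for $w'$. In $w'/w$, each pair $i<k$ containing $j$ with signs $(-,+)$ contributes $g^2/(g^2-1)$, where $g=a_i-a_k$. If $\e_j=+$, the root $e_1-e_j$ contributes $\frac{g(g+m_j+1)}{(g+1)(g+m_j)}$, where $g=a_1-a_j$. All other factors cancel. So the asserted product also satisfies \eqref{rec}.

\emph{The limit.} Any gap can be enlarged by lowering the later entries one at a time, starting with the last. Each step is one of the above translations or its inverse. It remains to show that $c\to1$ as all gaps tend to infinity.

The Casimir operators satisfy $C_G=C_H+E_{11}^2+\sum_{k>1}(E_{1k}E_{k1}+E_{k1}E_{1k})$. For $\e_k=+$ we have $E_{1k}u=0$, and for $\e_k=-$ the operator $E_{1k}E_{k1}$ is negative semidefinite. With $\lambda'=(b_2,\dots,b_n)$, this gives
$$\langle C_Hu,u\rangle\geq|\lambda|^2-|\rho|^2-\Lambda_1^2-\sum_{k>1}\e_k(\Lambda_1-\Lambda_k)=|\lambda'|^2+O(1).$$
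By Schmid's characterization \cite[Theorem 1.3]{Sch}, an irreducible unitary representation other than $\pi$ which contains $\Theta'$ also contains the type obtained by subtracting some positive non-compact root $\beta$. By the Dirac inequality, its Casimir eigenvalue is at most $|\lambda'-\beta|^2+O(1)$. So $(1-c)\min_\beta\langle\lambda',\beta\rangle$ is bounded, and $c\to1$.
\end{proof}

The next lemma is in the spirit of the ``fences'' of \cite{KS}.

\begin{lem}\label{fence}
Let $\sigma$ have infinitesimal character $(a_i)$. Let $Y$ be an irreducible Harish-Chandra module for $H$ with regular integral infinitesimal character $(b_k)$, and let $Y_k$ be its translate with $b_k$ lowered by $1$. If $\Hom_H(\sigma,Y)\neq0$ and $b_j-\frac12$ is not among the $a_i$, then $\Hom_H(\sigma,Y_j)\neq0$.
\end{lem}

\begin{proof}
Let $\mathsf S$ be standard. Let $B:\sigma\to\sigma\otimes\mathsf S'$ and $C:\sigma\otimes\mathsf S'\to\sigma$ be the off-diagonal blocks of $\Omega$. For an $H$-map $T:\sigma\to Y$ we claim that
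$$TC\prod_{k\neq j}\bigl(\Omega'-b_k+\tfrac n2\bigr)B=-\prod_i\bigl(b_j-a_i-\tfrac12\bigr)\,T.$$
Each $C\Omega'^tB$ lies in $U(\mathfrak g)^H$, which is generated by the centres of $U(\mathfrak g)$ and $U(\mathfrak h)$. So the claim is a polynomial identity in $(a,b)$, and may be checked on generic finite-dimensional pairs. There $\Omega$ acts on the $n$-dimensional space $\Hom_H(\sigma\otimes\mathsf S,Y)$ with eigenvalues $a_i-\frac{n-1}2$, and its block $\Omega'$ is diagonal with entries $b_k-\frac n2$. Evaluating the characteristic polynomial at $b_j-\frac n2$ gives the claim.

In general $\Hom_H(\sigma\otimes\mathsf S',Y)=\bigoplus_k\Hom_H(\sigma,Y_k)$, and $\Omega'$ acts on the $k$-th summand by $b_k-\frac n2$. Hence the $j$-th component of $TC$ is non-zero when $T\ne0$.
\end{proof}

\subsection{Restriction to a hyperplane}

We return to the global setting. For $\pi$ of rank $n$ as in Section \ref{coh}, put
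$$\delta(\pi)=\frac{P(\pi)}{\prod x_{v,i}(\Pi)^{\e_{v,i}}},\quad
\alpha(\Pi)=\frac{\Ad(\Pi)}{\varpi^{dn(n+1)/2}\prod x_{v,i}(\Pi)^{n+1-2i}},\quad
t_v(\Pi)=\frac{\prod_ix_{v,i}(\Pi)}{x_v(\omega_\Pi)}.$$
Our aim is to show that $\delta(\pi)=1$.

\begin{prop}\label{link}
Let $\sigma$ on $U(W\oplus\ell)$ and $\pi$ on $H=U(W)$ have a non-zero period and form a link at each archimedean place. Let $\eta_v$ be the sign of $\ell$. Then
\begin{equation}\label{linkeq}
\delta(\sigma)\,\alpha(\Sigma)^{-1}\prod_vt_v(\Sigma)^{\eta_v}=\delta(\pi)\,\alpha(\Pi)\prod_vt_v(\Pi)^{\eta_v}.
\end{equation}
\end{prop}

\begin{proof}
The deleted letter belongs to no pair $i<j$ with signs $(-,+)$. So $\sigma$ and $\pi$ have the same vector $\mathbf e$, and $\mathbf r$ generates under $K\cap H$ the dual coefficient module of $\pi$. Restrict coherent cohomology to the Shimura variety of $H\times U(\ell)$, and project to the corresponding bundle. This map is defined over $\Qb$ and restricts algebraic forms as functions.

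The $\pi$-component lies in $\pi\boxtimes\chi$, where $\chi$ has parameter $\omega_\Sigma/\omega_\Pi$. Hecke projections are algebraic. Thus, for algebraic $\varphi$ and $\phi$, the left side of \eqref{II} lies in $\Qb\cdot Q(\pi)Q(\chi)/Q(\sigma)$. By (G1), (L2) and Proposition \ref{constant}, the $L$-value is non-zero and we can arrange that $\prod I_v\in\Qb^\times$. Hence
$$\frac{P(\pi)P(\chi)}{P(\sigma)}\sim\varpi^{dN(N+1)/2}\,\frac{\LL(\Sigma,\Pi)}{\Ad(\Sigma)\Ad(\Pi)}.$$

Apply \eqref{RS} to the summands. In a link, $\sgn(a_i-b_j)$ is $1$, $-\e_i$ or $-1$ according as $i<j$, $i=j$ or $i>j$. The powers of $\varpi$ cancel, and the right side becomes
\begin{equation}\label{count}
\alpha(\Sigma)^{-1}\alpha(\Pi)^{-1}\prod_{v,i}x_{v,i}(\Sigma)^{\eta_v-\e_{v,i}}\prod_{v,j}x_{v,j}(\Pi)^{\e_{v,j}-\eta_v}.
\end{equation}
Now use \eqref{rankone} for $\chi$.
\end{proof}

\begin{prop}\label{hol}
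For every regular parameter, $\alpha(\Pi)=t_v(\Pi)=1$. For every holomorphic $\pi$ with regular parameter, $\delta(\pi)=1$.
\end{prop}

\begin{proof}
We use induction on $n$, over all CM fields. The case $n=1$ follows from \eqref{rankone} and the class number formula. Let $n\geq2$ and let $\pi$ be holomorphic. Any link below it has a holomorphic smaller member. By Lemma \ref{BS}, \eqref{linkeq} and induction,
\begin{equation}\label{holeq}
\delta(\pi)\prod_vt_v(\Pi)^{\eta_v}=\alpha(\Pi)
\end{equation}
for every possible choice of deleted signs $\eta_v$.

Let $F'/F$ be quadratic or biquadratic and as in Lemma \ref{descent}(2). For the word $+^{n-1}-$, both deletions are possible at each place. So all $t_w(\Pi_{F'})$ are trivial, and hence so are all $t_v(\Pi)$. For the word $+^n$, the Shimura datum is trivial, so $Q=1$ and $\delta=1$. Thus $\alpha(\Pi_{F'})=1$.

Take $F'$ biquadratic, with intermediate fields $F_1,F_2,F_3$. The Artin formalism and Proposition \ref{local}(1) give $\alpha(\Pi_{F'})\alpha(\Pi)^2=\prod_i\alpha(\Pi_{F_i})$. So $\alpha(\Pi)=1$, and \eqref{holeq} gives $\delta(\pi)=1$.
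\end{proof}

It follows that $t_v=1$ for all parameters, since each summand becomes a regular parameter after adding a character if necessary. Relation \eqref{linkeq} now reads
\begin{equation}\label{simple}
\delta(\pi)=\delta(\sigma)/\alpha(\Sigma),
\end{equation}
with $\alpha(\Sigma)=1$ when $\Sigma$ is regular. Also $\delta(\bar\pi)=\delta(\pi)^{-1}$, by \eqref{serre}.

Let $\pi$ have a regular parameter. Call it \textbf{upper} if no gap equal to $1$ has signs $(-,+)$, and \textbf{lower} if none has signs $(+,-)$. Conjugation exchanges the two conditions. Holomorphic representations are upper, and so are those with no gap equal to $1$.

\begin{prop}\label{oriented}
If $\pi$ is upper or lower, then $\delta(\pi)=1$.
\end{prop}

\begin{proof}
We may assume that $\pi$ is lower, and use induction on $n$. Append a remote letter $-$ at each place. This defines a link whose larger member is a discrete series. From that member, delete the first letter where the word begins with $+$, and the last letter elsewhere. Using Lemma \ref{BS} and \eqref{simple} twice, we get a lower representation of rank $n$ with the same $\delta$. Each word $+w$ has become $w-$, and the other words are unchanged.

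After at most $n$ repetitions, all words begin with $-$. The conjugate is then upper, and its words end with $-$. Deleting these letters gives a link to a lower representation of rank $n-1$.
\end{proof}

\subsection{The general case}\label{general}

Let $\pi_\infty$ be any discrete series of rank $n$, with words $w_v$. Put $r=n+1$, and fix an integer $s\geq2$ which is large in terms of $n$ only.

Let $\pi_\infty^+$ be the discrete series with words $w_v(-+)^r$ obtained by appending remote, widely separated pairs of entries, the two entries of a pair differing by $2s$. Let $\sigma_\infty$, with words $w_v(-+)^r-$ and a remote last entry, form a link with $\pi_\infty^+$. No entry of $\sigma_\infty$ lies between the two entries of a pair. Fix $\tau=\xi_1\boxplus\dots\boxplus\xi_r$, where $\xi_j$ is not conjugate self-dual and the entries of $\xi_j^{-1}$ are the midpoints of the $j$-th pairs.

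\begin{lem}\label{endoscopic}
Let $\pi$ on $U(W)$ have archimedean component $\pi_\infty$, and let its parameter satisfy Hypothesis \ref{D}. There is a cuspidal $\sigma$ on $U(W\oplus\mathbb H^r\oplus\ell)$, with a parameter and with archimedean component $\sigma_\infty$, whose Bessel period against $\pi$ is non-zero.
\end{lem}

\begin{proof}
A gap of $\pi_v$ contains two entries of $\sigma_v$ if its signs are $(+,-)$, none if they are $(-,+)$, and one otherwise. There are also $2n+3$ remote entries. Divide the entries into three types $T_0,T_1,T_2$ of rank $n+1$. Each of $T_1,T_2$ receives one entry from every gap with signs $(+,-)$, and is completed by remote entries. The rest form $T_0$.

By (L3), a discrete series of type $T_0$ is distinguished with $\pi_\infty$, for a totally negative line $\ell$. Lemma \ref{BS} gives a cuspidal parameter $\Sigma_0$ of type $T_0$ with a non-zero period against $\pi$.

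By Hypothesis \ref{D}, some $\tilde\pi$ with parameter $\Pi$ has equal adjacent signs exactly at the gaps where $\pi$ has signs $(+,-)$. Lemma \ref{BS} gives $\Sigma_1,\Sigma_2$ of types $T_1,T_2$ with non-zero periods against $\tilde\pi$, for one and the same line. By (L1), they have the same root numbers against all local summands of $\Pi^\vee$.

Put $\Sigma=\Sigma_0\boxplus\Sigma_1\boxplus\Sigma_2$. Then $\LL(\Sigma,\Pi)\neq0$, so (G1) gives a pair with non-zero Bessel period for the line $\ell$. The labels of its smaller member are those prescribed by $\Sigma_0$, so this member is $\pi$. By (L3) the larger member has archimedean component $\sigma_\infty$.
\end{proof}

\begin{prop}\label{eis}
There is $\kappa\in\mathbb P$, depending only on $F$, $\tau$ and the archimedean data, such that every pair $(\sigma,\pi)$ as in Lemma \ref{endoscopic} satisfies $\delta(\pi)=\kappa\,\delta(\sigma)/\alpha(\Sigma)$.
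\end{prop}

\begin{proof}
In this proof a \emph{constant} is a number whose class depends only on these data. The archimedean hermitian spaces, with their decompositions, are identified over $\Qb$ for different $W$.

Put $H=U(W\oplus\mathbb H^r)$, and let $\mathsf Q$ be its parabolic subgroup with Levi factor $GL_r\times U(W)$. Put $I=\Ind_{\mathsf Q}^H(\tau|\cdot|^s\otimes\bar\pi)$. Its Eisenstein series $\Eis(f)$ converges, since $s$ is large. We compute
$$\mathcal P=\int_{[H]}\varphi\cdot\Eis(f),\qquad\varphi\in\sigma,$$
in two ways.

\emph{Step 1: unfolding.} Let $B'$ be the intersection of the Bessel subgroup with $H$, and let $W_f$ be the Whittaker coefficient of $f$ along $GL_r$. The unfolding and the unramified calculation in \cite{BPC} (see \S1.3.4 there) give, up to a non-zero constant made of Hecke $L$-values,
\begin{equation}\label{unfold}
\mathcal P=\frac{L^S(s+\frac12,\Sigma\times\tau)}{L^S(s+1,\Pi\times\tau)}\int_{B'_S\backslash H_S}\mathcal B\bigl(\sigma(h)\varphi,W_f(h)\bigr)\,dh.
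\end{equation}
By (L1), $\mathcal B$ is a multiple of a product of local functionals. We take these to be fixed at infinity and defined over $\Qb$ at finite places. The integral is the same multiple of a product of local integrals $Z_v$. All representations are tempered, so these converge for $s$ beyond a bound depending only on $n$.

No $Z_v$ is identically zero. Indeed, sections supported near $\mathsf Q$ reduce it to a Rankin--Selberg integral over $GL_r$ modulo its maximal unipotent subgroup. The Bessel functions are Whittaker functions for the mirabolic group $GL_r\ltimes\mathbb G_a^r$. At a finite place they therefore include all compactly supported ones. So there are algebraic vectors for which $Z_v$ is a finite sum with value in $\Qb^\times$. At an archimedean place, the action of $\mathbb G_a^r$ multiplies the integrand by an arbitrary Schwartz function of the last row. Vanishing would thus descend to $GL_{r-1}$, and by induction to the value at the identity, which is absurd.

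\emph{Step 2: the archimedean vector.} The standard module $I_v$ is cohomologically induced from a principal series of $U(1,1)^r\times U(1)^n$ \cite[Theorem 6.6.15]{Vo}. This is in the good range, because each pair consists of adjacent entries. The principal series of each $U(1,1)$ has two discrete series as submodules and a finite-dimensional quotient. So $I_v$ has a submodule which is a sum of $2^r$ discrete series. Every other constituent is induced from a representation with a finite-dimensional factor, and is killed by translation to the wall where the corresponding pair of entries meet \cite[Chapter VII]{KV}.

No entry of $\sigma_v$ lies inside a pair. By repeated use of Lemma \ref{fence}, those other constituents have no invariant pairing with $\sigma_v$. Among the discrete series, only $\bar\pi_v^+$ has one, by (L3). So $Z_v$ is non-zero on $\sigma_v\otimes\bar\pi_v^+$. By (L1) and Proposition \ref{constant}, it is non-zero on the highest weight vector of $\sigma_v$ tensored with the conjugate of that of $\pi_v^+$.

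Fix this $f_\infty\in\bar\pi_\infty^+\subset I_\infty$. Take $\varphi$ algebraic. Take the finite part of $f$ algebraic for the structure induced by the algebraic forms of $\bar\pi$. By Step 1 we can arrange that $\mathcal P\neq0$. Combining \eqref{unfold} and \eqref{II}, we get
\begin{equation}\label{first}
|\mathcal P|^2\sim\text{constant}\cdot Q(\sigma)Q(\bar\pi)\,\frac{\LL(\Sigma,\Pi)}{\Ad(\Sigma)\Ad(\Pi)}\left|\frac{L(s+\frac12,\Sigma\times\tau)}{L(s+1,\Pi\times\tau)}\right|^2.
\end{equation}

\emph{Step 3: rationality.} Let $D,D_0$ be the dimensions of the Shimura varieties $Sh$, $Sh_0$ of $H$ and $U(W)$. The discrete series $\bar\pi^+_\infty$ turns our Eisenstein series into a closed $D$-form $\omega$ on $Sh$, with algebraic coefficients. It has moderate growth and is of pure Hodge type, say of filtration degree $a$. Forms of moderate growth compute the Hodge filtration and its graded pieces, which are sums of coherent cohomology groups of canonical extensions \cite{Ha90,Su}. So $[\omega]\in F^aH^D(Sh)$.

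As in Proposition \ref{link}, $\varphi$ restricts to an algebraic class for a subcanonical extension on $Sh$, up to a CM period of $U(\ell)$. This period depends only on the infinity type. Hence $\mathcal P$ is a non-zero constant times the value on $[\omega]$ of a $\Qb$-rational linear form on $\mathrm{Gr}_F^aH^D(Sh)$. In particular $[\omega]\notin F^{a+1}$.

Let $\m$ be the Hecke ideal of $I$. By base change and strong multiplicity one, the cuspidal data with these eigenvalues are the $(\xi_1|\cdot|^s,\dots,\xi_r|\cdot|^s;\pi')$, where $\pi'$ has parameter $\Pi^\vee$. Their Weyl stabilizers are trivial. In Kostant's theorem, each added pair contributes one to the length, and one more for every entry already present. The total is $D-D_0$. So the cohomology of each corresponding $I_\infty$ begins with a line in degree $D$. As in Proposition \ref{betti}, it follows that restriction to the face of $\mathsf Q$, followed by projection to the leading constant term, is an isomorphism
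\begin{equation}\label{res}
H^D(Sh)_\m\ \cong\ \Ind\bigl(\tau_f|\cdot|^s\otimes H^{D_0}(Sh_0)[\Pi^\vee]\bigr).
\end{equation}

We now use the theorem of Harris and Zucker \cite{HZ}. Restriction to a Borel--Serre face is a morphism of mixed Hodge structures which respects the de Rham $\Qb$-structures. Here each Kostant--K\"unneth component of the face carries the structures of the boundary Shimura variety, tensored with the Betti cohomology of the linear factor. In our case the boundary datum is that of $U(W)$ times a torus. The torus contributes a CM period, and $GL_r$ contributes a Betti period of $\tau|\cdot|^s$. Both are constants.

The image of $[\omega]$ under \eqref{res} is an archimedean constant times the section defined by the finite part of $f$. Its values are harmonic forms attached to algebraic forms of $\bar\pi$. They have pure Hodge type, and their graded classes are algebraic up to a constant. Since \eqref{res} is strict and $[\omega]\in F^a\smallsetminus F^{a+1}$, their filtration degree is $a$. So the class of $\omega$ in $\mathrm{Gr}_F^a$ is algebraic up to a non-zero constant. Therefore $\mathcal P$ is a constant.

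\emph{Step 4: comparison.} Apply \eqref{RS} in \eqref{first}. The complex conjugates of the twisted values are obtained by replacing each $\xi_j$ by $\check\xi_j$, which has the same type. Thus each $\xi_j$ contributes to the exponents of $x(\Sigma)$ and $x(\Pi)$ exactly as the two entries of its pair would in the link $(\sigma_\infty,\pi_\infty^+)$. The ratio of $L$-values in \eqref{first} is therefore a constant times \eqref{count}, with $\eta_v=-1$. Finally, $Q(\bar\pi)=Q(\pi)^{-1}$ and $\alpha(\Pi)=t_v=1$, and the CM periods of the central characters are constants. The proposition follows.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $\pi$ be a cuspidal representation of a unitary group $U(V)$ over a CM field, with regular parameter $\Pi$. Suppose either that $\Pi$ satisfies Hypothesis \ref{D}, or that $\pi$ is upper or lower. Then
$$P(\pi)\sim\prod_{v,i}x_{v,i}(\Pi)^{\e_{v,i}},\qquad Q(\pi)\sim\prod_{\e_{v,i}=-}x_{v,i}(\Pi)^{-2}.$$
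\end{thm}

\begin{proof}
The formulas are equivalent since $t_v=1$. By Proposition \ref{oriented} we may assume Hypothesis \ref{D}. Let $k_v$ be the largest $i$ with $a_{v,i}-a_{v,i+1}=1$, or $0$ if there is none. We use induction on $k(\pi)=\sum_vk_v$, in all ranks at once. Proposition \ref{oriented} covers $k(\pi)=0$. Otherwise choose $v_0$ with $k_{v_0}>0$, and suppose first that $w_{v_0}$ begins with $+$.

Whenever we pass to a hyperplane below, we choose it, if its dimension is even, so that its unitary group is not quasi-split at some finite place. This is possible by weak approximation for the complementary line. The representations given by Lemma \ref{BS} then satisfy Hypothesis \ref{D}, by Lemma \ref{descent}(1).

Take $\sigma$ from Lemma \ref{endoscopic}. Delete its first letter at $v_0$ and its last letter at the other places. Lemma \ref{BS} gives a linked representation $\pi'$ with non-zero period. Its entries are those of $\pi$, except the first at $v_0$, followed by widely spaced ones. So $k(\pi')=k(\pi)-1$. By induction and \eqref{simple}, $\delta(\sigma)/\alpha(\Sigma)=1$. Hence $\delta(\pi)=\kappa$ by Proposition \ref{eis}. Thus $\delta$ takes the same value on all representations with archimedean component $\pi_\infty$ which satisfy Hypothesis \ref{D}.

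It remains to find one of them with $\delta=1$. Append a single remote letter $-$ to form a link $(\sigma_{1,\infty},\pi_\infty)$. Choose $n+1$ conjugate self-dual characters having the entries of $\sigma_{1,\infty}$ and pairwise distinct at some inert place. The label at that place can be chosen to satisfy the product formula. So their sum is the parameter of a cuspidal $\sigma_1$ with component $\sigma_{1,\infty}$. Apply Lemma \ref{BS} to $\sigma_1$ twice. Deleting the last letter everywhere gives $\pi_1$ with component $\pi_\infty$. Deleting instead the first letter at $v_0$ gives $\pi_2$ with $k(\pi_2)=k(\pi)-1$. By \eqref{simple} and induction, $\delta(\pi_1)=\delta(\pi_2)=1$.

If $w_{v_0}$ begins with $-$, then the word of $\bar\pi_{v_0}$ ends with $-$. Apply to $\bar\pi$ the mirror image of this subsection: place $+(-+)^r$ on the left, and delete the last letter at $v_0$ and the first letter elsewhere. The conjugates of the resulting $\pi'$ and $\pi_2$ have smaller $k$, so $\delta(\bar\pi)=1$.
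\end{proof}

\section{Applications}

\subsection{Automorphic induction}

\begin{thm}\label{AI}
Let $L/F$ be an extension of CM fields with solvable Galois closure. Let $\pi$ be as in Theorem \ref{main}, and suppose that $\Pi$ is automorphically induced from a regular representation $A$ over $L$. Give each entry of $A$ the sign $\e_{w,j}$ which it has in $\pi$. Then
$$P(\pi)\sim\prod_{w,j}x_{w,j}(A)^{\e_{w,j}}.$$
In particular, if $A=\chi$ is a Hecke character, then
$$P(\pi)\sim p(\check\chi,\Phi_\pi),\qquad\Phi_\pi=\{\iota_w:\e_w=-\}\cup\{\bar\iota_w:\e_w=+\}.$$
\end{thm}

\begin{proof}
Let $\tilde L$ be the Galois closure, which is a CM field. Then $\Pi_{\tilde L}$ is the isobaric sum of the base changes of $A$ along the $F$-embeddings $L\to\tilde L$. By Proposition \ref{local}(1), an entry has the same local period in $\Pi$, in $\Pi_{\tilde L}$ and in $A$. Apply Theorem \ref{main}.
\end{proof}

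If $\Pi$ is cuspidal and descends to every signature, then every CM type of $L$ occurs as $\Phi_\pi$. For $F$ imaginary quadratic and the word $+^{n-s}-^s$, we have $\Phi_\pi=\Phi_{s,\chi}$. We thus recover Theorems 4.1 and 4.2 of \cite{Lin1} modulo $\Qb^\times$, for hermitian spaces and without supercuspidality. For $n$ even, the extra factors there are the periods of the twist which makes the type half-integral.

\subsection{Endoscopy, base change and factorization}

\begin{cor}
Let all the representations below be as in Theorem \ref{main}.
\begin{enumerate}
\item $P(\pi)$ depends only on $\Pi$ and the words, and not on the hermitian space or the member of the packet at finite places.
\item If $\Pi=\boxplus_k\Pi_k$, and $\pi_k$ has parameter $\Pi_k$ and the signs inherited from $\pi$, then $P(\pi)\sim\prod_kP(\pi_k)$.
\item If $L/F$ is a solvable Galois CM extension, and $\pi_L$ has parameter $\Pi_L$ and the words of $\pi$, then $P(\pi_L)\sim P(\pi)^{[L:F]}$.
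\item Put $P^{(s)}(\Pi,v)=\prod_{i\leq n-s}x_{v,i}(\Pi)\prod_{i>n-s}x_{v,i}(\Pi)^{-1}$. If $\pi$ is holomorphic of signatures $(n-s_v,s_v)$, then $P(\pi)\sim\prod_vP^{(s_v)}(\Pi,v)$. If its only minus sign is at $(v,i)$, then $Q(\pi)\sim P^{(n-i+1)}(\Pi,v)/P^{(n-i)}(\Pi,v)$.
\end{enumerate}
\end{cor}

\begin{proof}
Combine Theorem \ref{main} with Proposition \ref{local}(1).
\end{proof}

Part (4) gives, modulo $\Qb^\times$ and in every weight, the factorization of \cite[Conjecture 0.2]{Lin3} and the relation for ball quotients studied in \cite{GHL}.

\subsection{Final remarks}

For cuspidal $\Pi$, one case is not covered: $n$ is even, $\Pi$ does not descend to every signature, and $\pi$ has gaps equal to $1$ with signs $(+,-)$ and with signs $(-,+)$. The root number of $\Sigma_1\times\Pi^\vee$ in Lemma \ref{endoscopic} may then be forced to be $-1$. For non-cuspidal $\Pi$ the same obstruction may arise from each summand. We also leave open the Galois equivariant form of Theorem \ref{main}, since our argument takes square roots in $\mathbb P$.

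\end{document}
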